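\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{introthm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{introdef}{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ru}{Ru}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\tw}{tw}

\begin{document}
\title{A two-term Weyl law for the min-max widths of a surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the sub-leading asymptotics of the min-max widths $\omega_p$ of a closed Riemannian surface of area $A$. If the closed geodesics have measure zero, as they do generically, then $\omega_p=\sqrt{\pi Ap}-\frac14\Ru+o(1)$, where $\Ru$ is the Ruelle invariant of the geodesic flow. This is the formula that Hutchings conjectured for ECH capacities, and whose algebro-geometric form appears in Wormleighton's work on algebraic capacities. The error $\omega_p-\sqrt{\pi Ap}$ therefore tends to zero on every negatively curved surface, and generically the widths detect conjugate points. The proof replaces the metric by a system of curves and uses a Riemann--Roch estimate for real nodal curves.
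\end{abstract}
\maketitle

\section{Introduction}

Wormleighton \cite{wo} compares three sequences that obey Weyl laws: the algebraic capacities of a polarised surface, the ECH capacities of a symplectic $4$-manifold, and the min-max widths of a Riemannian manifold. He computes the sub-leading asymptotics of the first by Riemann--Roch, relates the answer to the Ruelle invariant, and suggests that the ties with min-max theory go further. We show that the Ruelle invariant is also the second term for the widths of a Riemannian surface.

\subsection{Min-max widths and the Ruelle invariant}

Throughout, $\Sigma$ is a smooth closed connected Riemannian surface of area $A$, not necessarily orientable. Its widths $\omega_p$, also called its volume spectrum, are recalled in \S\ref{sec:cont}. Liokumovich--Marques--Neves \cite{lmn} proved the Weyl law conjectured by Gromov, and Chodosh--Mantoulidis \cite{cm} found its constant: $\omega_p\sim\sqrt{\pi Ap}$. We study the error terms
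$$e_p(\Sigma):=\omega_p-\sqrt{\pi Ap}.$$

\begin{introdef}
Give the unit tangent bundle $U\Sigma$ its Liouville measure, of total mass $2\pi A$. For $v\in U\Sigma$ let $N_T(v)$ be the number of conjugate points along the geodesic of length $T$ with initial vector $v$. Let $\ell(v)$ be the least period of this geodesic, with $\ell(v)=\infty$ if it is not closed. Set
$$\Ru(\Sigma):=\lim_{T\to\infty}\frac1{2T}\int_{U\Sigma}N_T(v)\,dv,\qquad \Pi(\Sigma):=\int_{U\Sigma}\frac{dv}{\ell(v)}.$$
\end{introdef}

Each conjugate point is half a turn of the linearised flow, so $\Ru(\Sigma)$ is the Ruelle invariant of the geodesic flow in the vertical framing.

\begin{introthm}[Thm.~\ref{thm:main}]\label{thm:1}
There is an absolute constant $C$ such that every $\Sigma$ satisfies
$$\limsup_{p\to\infty}\Big|e_p(\Sigma)+\frac14\Ru(\Sigma)\Big|\le C\,\Pi(\Sigma).$$
In particular, if the closed geodesics have measure zero in $U\Sigma$ then
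$$\omega_p=\sqrt{\pi Ap}-\frac14\Ru(\Sigma)+o(1).$$
\end{introthm}

The hypothesis is the one in the two-term Weyl law of Duistermaat--Guillemin \cite{dg} for eigenvalues. It holds for all bumpy metrics, and so generically. It cannot be dropped. The unit sphere has $\omega_p=2\pi\lfloor\sqrt p\rfloor$ by \cite{cm}, so $e_p$ oscillates between $-2\pi$ and $0$. The midpoint is $-\frac14\Ru=-\pi$.

\begin{introthm}[Cor.~\ref{cor:conj}]
If $\Sigma$ has no conjugate points, for instance if it is hyperbolic, then $e_p(\Sigma)\to0$. Conversely, if the closed geodesics have measure zero and $e_p(\Sigma)\to0$, then $\Sigma$ has no conjugate points.
\end{introthm}

To our knowledge, earlier information at this order comes only from exact computations on surfaces of constant curvature, such as the sphere \cite{cm} and the hemisphere \cite{mk}. Sun \cite{sun} has recently computed the widths of flat tori and their finite quotients, and announces finer asymptotics for those surfaces.

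\subsection{Min-max widths and capacities}

The unit codisc bundle of $\Sigma$ has volume $\pi A$, so Thm.~\ref{thm:1} can be written
$$2\omega_p=2\sqrt{p\vol(D^*\Sigma)}-\tfrac12\Ru(\Sigma)+o(1).$$
Hutchings \cite[Conj.~1.5]{hu} conjectured this formula for the ECH capacities of a generic star-shaped domain, and proved it for strictly convex or concave toric domains. Edtmair \cite{ed} showed that the ECH error is bounded for smooth domains in $\R^4$. The Ruelle invariant also governs the link spectral invariants of autonomous disc maps \cite{chmss}. For algebraic capacities with an integral polarisation, the error oscillates about minus half of an algebraic Ruelle invariant, with a range called the gap \cite{wo}. In Thm.~\ref{thm:1} the size of such oscillations is controlled by $\Pi$.

We use no Floer theory. The link with algebraic capacities is a dimension count. In \S\ref{sec:disc} we define widths $w_p$ for a system of curves, measuring the length of a cycle by how often it crosses the system. Replacing a metric by curves, with crossings as area, is an idea developed by Cossarini \cite{cos} for filling problems. Sweepouts by polynomials go back to Gromov and Guth \cite{gu}.

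\begin{introthm}[Thm.~\ref{thm:rr}]
Take $s$ arcs with $c$ crossings, and replace each arc by any number of parallel copies of total weight $\hbar$. Then $w_p\le\hbar(p+c)$ for all $p$, and $w_c\ge\hbar(2c-s)$.
\end{introthm}

The upper bound is Riemann--Roch on a rational curve with $c$ nodes. The lower bound says that it is nearly sharp at $p=c$.

To prove Thm.~\ref{thm:1} we approximate the metric by many geodesics and cut them rarely. We then gather them into parallel bundles by Reidemeister III moves, which preserve $w_p$. A bundle makes a half twist at each conjugate point. A half twist on $k$ arcs has $k^2/2-k/2$ crossings, and the linear terms add up to the Ruelle invariant. The argument does not use the known first term, and so also gives another derivation of the constant $\sqrt\pi$.

\subsection{Future directions}
\begin{itemize}
\item \emph{Rates:} Our proof gives no rate of convergence. It would be interesting to find one for hyperbolic surfaces.
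\item \emph{Other dimensions:} The method is two-dimensional. It does not address the question in \cite{wo} of whether codimension two widths equal algebraic capacities.
\end{itemize}

\subsection*{Outline}
In \S\ref{sec:disc} we construct the discrete widths, and in \S\ref{sec:cont} we compare them with $\omega_p$. In \S\ref{sec:asy} we estimate them for some model diagrams. In \S\ref{sec:flow} we cut the geodesic flow into these models and prove the main results. The letter $C$ always denotes an absolute constant. Constants implied by $O(\cdot)$ may depend on all data fixed so far.

\section{Constructing discrete widths}\label{sec:disc}

\subsection{Diagrams}

For a linearly or cyclically ordered list of real numbers, let $S$ be the largest number of sign changes obtainable by giving a sign to each zero entry \cite{gk}. Call a pair of consecutive entries \emph{definite} if both are positive or both are negative. We use two elementary facts.
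\begin{itemize}
\item[(S1)] $S$ is upper semicontinuous. It does not increase if we delete an entry, repeat a nonzero entry, replace a zero by any number, or replace an indefinite pair by a single arbitrary entry.
\item[(S2)] If a smooth function on an interval has at most $n$ zeros with multiplicity, its values at increasing points have $S\le n$. Conversely, any nonzero pattern of signs and zeros with $S\le n$, at given increasing points, is realised by a polynomial of degree at most $n$.
\end{itemize}
For the converse, put a root at each zero entry, and one more between successive nonzero entries when parity requires it.

A \emph{diagram} $\Gamma$ consists of a finite set $V$ of \emph{crossings}, finitely many linear or cyclic lists called \emph{strands} in which each crossing occurs twice in total, and a \emph{weight} $\eps>0$. Any system of curves on a surface with transverse double points gives a diagram. The \emph{mass} of a set of strands is $\eps$ times their number, and $\vol(\Gamma):=\eps^2\#V$. The \emph{cost} of $f\in\R^V$ is $\eps\sum S(f|_\gamma)$, summed over strands $\gamma$. The set $U_L$ of vectors of cost at most $L$ is open and symmetric.

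For a space with a free involution, let $\ind$ be the least $k$ such that the $k$th power of the first Stiefel--Whitney class of the double cover vanishes \cite{fr}. It is monotone under odd maps and subadditive over invariant open covers, and $\ind(\R^k\setminus0)=k$. We set $\ind U_L=\infty$ if $0\in U_L$.

\begin{definition}
The $p$th \emph{width} of $\Gamma$ is $w_p(\Gamma):=\min\{L:\ind U_L>p\}$.
\end{definition}

Order the sign vectors in $\{0,\pm1\}^V$ by $f\le f'$ if $f'$ is obtained from $f$ by changing zeros. When $0\notin U_L$, the set $U_L$ is equivariantly homotopy equivalent to the \emph{order complex} of the sign vectors it contains. The simplices of this complex are the chains $f_0<\dots<f_k$.

\subsection{Properties}

A \emph{Reidemeister III move} reverses three disjoint consecutive pairs of entries, consisting of crossings $\{u,v\}$, $\{v,w\}$ and $\{w,u\}$.

\begin{prop}\label{prop:prop}
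The widths have the following properties.
\begin{itemize}
\item (Deletion) Deleting or smoothing a crossing, or deleting a strand, does not increase $w_p$.
\item (Cutting) Cutting a strand, or joining two ends, changes $w_p$ by at most $\eps$.
\item (Disjoint Union) $w_{p+q}(\Gamma\amalg\Gamma')\ge w_p(\Gamma)+w_q(\Gamma')$.
\item (Invariance) Reidemeister III moves preserve $w_p$.
\end{itemize}
\end{prop}

\begin{proof}
For Deletion, forgetting the relevant coordinates is an odd map that does not increase cost. A cut changes each cost by at most $\eps$. If $L<w_p(\Gamma)+w_q(\Gamma')$, then $U_L(\Gamma\amalg\Gamma')$ is covered by the open set where the cost on $\Gamma$ is below $w_p(\Gamma)$ and the open set where the cost on $\Gamma'$ is below $w_q(\Gamma')$. Their indices are at most $p$ and $q$.

For Invariance it suffices, by symmetry, to map $U_L$ oddly to the corresponding set after the move. Let $x,y,z$ be the values of $f$ at the three crossings. We replace them by $s-x,s-y,s-z$, with $s$ to be chosen. A pair $(x,y)$ then becomes $(s-y,s-x)$, which is a translate of it.

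Among the translates of a pair, every indefinite one maximises $S$, whatever the other entries are. Let $M(f)$ be the cost when each of the three pairs is separately translated to have sum zero. Then $M$ is upper semicontinuous, and where $M\le L$ any $s$ will do.

On the relatively closed set $U_L\cap\{M>L\}$ some pair is definite. This set therefore splits into two relatively closed sets: $F_+$, where two of $x,y,z$ are positive, and $F_-=-F_+$. Choose an odd continuous function $\chi$ on $U_L$ equal to $\pm1$ on $F_\pm$, and put $s=2\chi\max(|x|,|y|,|z|)$. On $F_+$ each old pair contains a positive entry and each new pair is positive, so the cost does not increase. The same holds on $F_-$ with signs reversed.
\end{proof}

Write $\Gamma\approx_b\Gamma'$ if the diagrams are related by Reidemeister III moves and at most $b/\eps$ cuts and joins. Their volumes then agree and their widths differ by at most $b$. We often use the following form of Ringel's theorem \cite{ri,cim}. Two systems of simple arcs in a disc with the same endpoint pairs, in each of which any two arcs cross at most once, are related by Reidemeister III moves.

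\subsection{Riemann--Roch for cables}

An \emph{$N$-cable} of a diagram replaces each strand by $N$ parallel copies and each crossing by an $N\times N$ grid. Between grids the copies of a strand may also cross one another.

\begin{thm}\label{thm:rr}
Let $\Gamma$ be an $N$-cable, of weight $\eps$, of a diagram with $c$ crossings and $s$ strands, all linear. Put $\hbar=N\eps$. Then $w_p(\Gamma)\le\hbar(p+c)$ for all $p$, and $w_c(\Gamma)\ge\hbar(2c-s)$.
\end{thm}

\begin{proof}
Lay the $s$ strands one after another along a compact interval, so that a crossing $v$ occurs at two points $t_v,t_v'$. The polynomials $P$ of degree at most $p+c$ with $P(t_v)=P(t_v')$ for all $v$ form a space of dimension at least $p+1$. Give the entry $(i,j)$ of the grid over $v$ the value
$$P(t_v+j\eta)+P(t_v'+i\eta)-P(t_v).$$
Place the remaining crossings at suitable points $t$ between the grids and give them the values $P(t)$. Along each copy we see the values of a function that is $C^\infty$ close to $P$. For small $\eta$, uniformly for $P$ in the unit sphere, this function has at most $p+c$ zeros with multiplicity. The upper bound follows from (S2).

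For the lower bound, smooth the crossings outside the grids and join the $s$ strands end to end. It remains to prove $w_c\ge(2c-1)\hbar$ when $s=1$. We now allow the copies to have different weights with sum $\hbar$. Fix $L<(2c-1)\hbar$. If there is only one copy then $U_L\subseteq\R^c\setminus0$, so $\ind U_L\le c$. By induction it suffices to map $U_L$ oddly to the corresponding set for the cable in which copies $1$ and $2$ are merged and their weights added.

Each copy passes through a grid $2c$ times, and each time it meets copies $1$ and $2$ at two consecutive crossings. Call such a pair a \emph{rung}. If every rung is indefinite then every copy has $S\ge2c$. So each $f\in U_L$ has a definite rung.

The rungs are ordered along copies $1$ and $2$; place them at increasing points of $\R$. In the grid over $v$ these two copies meet each other in a $2\times2$ block. They run along its rows on the first passage and along its columns on the second. Let $t_v$ now be a point between the two rungs formed by the columns, and $t_v'$ a point between the two formed by the rows.

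For a sign vector $f\in U_L$, select whichever of copies $1,2$ has smaller $S$, taking copy $1$ in a tie. Call this value $n(f)$. Choose a polynomial $P_f$ of degree at most $n(f)$, with $P_{-f}=-P_f$, such that:
\begin{itemize}
\item at each rung where the selected copy has a nonzero entry, $P_f$ has the sign of that entry;
\item at each $t_v$ or $t_v'$, it has the sign of the two adjacent entries of the selected copy if they are definite, and vanishes otherwise.
\end{itemize}
This pattern has $S\le n(f)$, so $P_f$ exists by (S2).

Consider a point in the interior of a simplex $f_0<\dots<f_k$, and let $P$ be the corresponding convex combination of the $P_{f_j}$. Its degree is at most $n(f_0)$. At each definite rung of $f_0$ it has the sign of that rung, so $P\ne0$. We also claim
\begin{equation}\label{eq:node}
P(t_v)P(t_v')\ge0.
\end{equation}
If $P(t_v)>0$ then the block has a positive row in some $f_j$, and hence in $f_k$. If $P(t_v')<0$ it likewise has a negative column in $f_k$. These cannot both happen, and the opposite signs are excluded in the same way.

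Give the self-crossing of the merged copy over $v$ the value $P(t_v)+P(t_v')$. Replace each rung outside the blocks by the value of $P$ there, and interpolate all other entries linearly. This defines an odd continuous map. By \eqref{eq:node}, the signs along the merged copy are those of $P$, except that some zeros may be changed. So that copy has $S\le n(f_0)$. By (S1), every other copy has $S$ at most its value for $f_0$. The cost is therefore at most $L$.
\end{proof}

\section{Continuity for discrete widths}\label{sec:cont}

The sets of finite perimeter in $\Sigma$, with the $L^1$ topology and complementation as involution, double cover the space of null-homologous mod $2$ cycles. A \emph{$p$-sweepout} is an odd continuous map to this space of sets from a finite complex with a free involution of index greater than $p$. It has \emph{no concentration of mass} if the perimeter inside balls of radius $\rho$ tends to zero with $\rho$, uniformly over the family. The width $\omega_p$ is the infimum, over such sweepouts, of the supremum of the perimeter \cite[\S2.1]{cm}.

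We may restrict to $p$-dimensional complexes. By \cite[Thms.~3.9, 3.10]{mn} we may also restrict to sweepouts that are continuous in mass, meaning that nearby members differ by sets of small perimeter. We need the following interpolation lemma, of a kind familiar from Almgren--Pitts theory. Let $K_L$ be the compact space of sets of perimeter at most $L$.

\begin{lemma}\label{lem:interp}
Given $p,L,\eta$ there is $\delta>0$ with the following property. Suppose an odd map from the vertices of a finite $p$-dimensional complex to $K_L$ sends adjacent vertices to sets at $L^1$ distance less than $\delta$. Then it extends to an odd continuous map to $K_{L+\eta}$ with no concentration of mass.
\end{lemma}

\begin{proof}
Given $E\in K_L$, choose a Morse function $h$ whose level sets carry none of the perimeter of $E$. A generic height function for an embedding of $\Sigma$ will do. Join any set $F$ to $E$ through
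$$F_t=(E\cap\{h\le t\})\cup(F\cap\{h>t\}).$$
We claim that $\Per(F_t)\le\Per(F)+\eta$ for all $t$ when $F$ is close to $E$.

Fix levels $t_j$ so that $E$ has very little perimeter between consecutive ones, and let $t_j\le t<t_{j+1}$. By the coarea formula, $E\triangle F$ has a short slice at some level $t'\in(t_{j-1},t_j)$. The field $\nabla h/|\nabla h|$ has integrable divergence. So the slice at level $t$, taken from below, has length at most $\Per(F;\{t'<h<t\})$ plus a small error. By lower semicontinuity, $\Per(E;\{h<t\})$ is at most $\Per(F;\{h<t_{j-1}\})$ plus a small error. Adding $\Per(F;\{h\ge t\})$ to these two bounds proves the claim.

By compactness finitely many such neighbourhoods, as small as we like, cover $K_L$. Use these contractions to extend the map one skeleton at a time, treating opposite simplices by complementation. Every resulting set is patched together from finitely many fixed sets along at most $p$ level curves of finitely many Morse functions. Hence mass does not concentrate.
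\end{proof}

Let $\mu$ be the Crofton measure on unoriented geodesics. On geodesics crossing a curve at angle $\theta\in(0,\pi)$ it is $\frac12\sin\theta\,d\theta\,dx$, so that length is the integral of intersection numbers. The measure $\nu=\mu\otimes dt$ on $\mathbb P(T\Sigma)$ is a quarter of the image of Liouville measure.

Suppose that almost every geodesic is cut into \emph{pieces} along finitely many transversals, and that the pieces have lengths bounded above and below. Let $b$ be the $\mu$-measure of the space of pieces. Consider diagrams $\Gamma_n$ of weights $\eps_n\to0$, formed by closed curves made of such pieces, with corners allowed. Call them \emph{equidistributed} if $\eps_n$ times the counting measure on their pieces converges weakly to $\mu$.

\begin{prop}\label{prop:conv}
If $\Gamma_n$ is equidistributed then $\vol(\Gamma_n)\to\pi A/4$ and, for each $p$,
$$\omega_p-b\le\liminf_{n\to\infty} w_p(\Gamma_n)\le\limsup_{n\to\infty} w_p(\Gamma_n)\le\omega_p.$$
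\end{prop}

\begin{proof}
By Crofton's formula the volume tends to half the total mass of $\nu$, which is $\pi A/4$.

\emph{Upper bound.} Let $L>\omega_p$ and $\delta>0$. Finely triangulate a mass-continuous $p$-sweepout. The sets at its vertices then have perimeter less than $L$, and adjacent ones differ by sets of perimeter and area less than $\delta$. Approximating the partition they generate by a polygonal one \cite{bcg}, we may assume that they are generic geodesic polygons.

Divide $\Sigma$ into small convex triangles. Order the crossings of $\Gamma_n$ first by triangle and then by distance from a chosen point of the triangle. Along any piece this order has boundedly many monotone runs. Assign equal consecutive subintervals of $[0,1]$ to the crossings in this order.

Order the vertices of each parameter simplex compatibly with faces and the involution, and let $E_0,\dots,E_p$ be their sets. The barycentric coordinates of a point divide $[0,1]$ into consecutive intervals $J_0,\dots,J_p$. For a crossing $v$, consider the function equal on $J_i$ to $1$ if $v\in E_i$ and to $-1$ otherwise. Let $f(v)$ be its average over the subinterval of $v$. This is an odd continuous map to $\R^V$, and at most $p$ entries involve more than one $E_i$.

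On pieces missing every $E_i\triangle E_0$, the signs are those given by $E_0$. The other pieces have mass $O(\delta)$. On each of them the index $i$ switches $O(1)$ times, and further sign changes occur only at $\partial E_0$ or some $\partial(E_i\triangle E_0)$. Crofton's formula bounds the cost by $L+O(\delta)+o(1)$.

\emph{Lower bound.} Suppose $w_p(\Gamma_n)\le L$ along a subsequence. A point of the order complex of $U_L$ is a vector with entries in $[-1,1]$. Interpolate it linearly along the strands to a function $\phi_n$. Its total variation, weighted by $\eps_n$, is at most $2L$. Let $\nu_n$ be $\eps_n$ times length on the tangent lift of $\Gamma_n$. We claim that every weak limit of such measures $\phi_n\nu_n$ is $(2\cdot1_E-1)\nu$ for some $E\in K_{L+b}$.

Cover $\Sigma$ with bounded overlap by discs of small radius $\rho$. The chords cut from $\Gamma_n$ by these discs have total weight comparable to $1/\rho$. Since the crossings become dense along the strands, the chords on which $\phi_n$ is not identically $1$ or $-1$ have total weight $O(1)$. So do the chords containing a corner. Thus in most discs nearly all chords have a sign, and chords of opposite signs do not cross.

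It follows that nearly all chords of such a disc have the same sign. Otherwise, in the limit, the chords of a Euclidean disc would be covered by two nonempty closed sets with no crossings between them. The space of chords is connected, so some chord would lie in both sets and be crossed by no chord, which is absurd.

Letting $\rho\to0$ shows that the limit has the form $(2\cdot1_E-1)\nu$. Its derivative along the geodesic flow has mass at most $2L+2b$, the second term coming from the ends of pieces. By Crofton's formula $\Per(E)\le L+b$, which proves the claim.

On the compact space $K_{L+b}$ the weak and $L^1$ topologies agree. For large $n$, finely subdivide the $p$-skeleton of the order complex and oddly assign a nearby set of $K_{L+b}$ to each vertex. Lem.~\ref{lem:interp} then gives $\omega_p\le L+b$.
\end{proof}

\section{Asymptotics for discrete widths}\label{sec:asy}

From now on a diagram stands for a sequence of diagrams with $\eps\to0$ whose masses and volumes converge. Inequalities hold up to errors that vanish along the sequence, all other parameters being fixed. For $\hbar>0$ we put $N=\lceil\hbar/\eps\rceil$, and ``mass $k\hbar$'' means exactly $kN$ strands.

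\begin{definition}
The \emph{defect} of a diagram of volume $v$ is $d_\hbar(\Gamma):=2v/\hbar-w_{\lfloor v/\hbar^2\rfloor}(\Gamma)$.
\end{definition}

By Prop.~\ref{prop:prop} the defect is subadditive under disjoint union and changes by at most $b$ under $\approx_b$. If $\Gamma'$ is obtained from $\Gamma$ by deletions and smoothings then
\begin{equation}\label{eq:del}
d_\hbar(\Gamma)\le d_\hbar(\Gamma')+2(\vol\Gamma-\vol\Gamma')/\hbar.
\end{equation}
By Thm.~\ref{thm:rr}, an $N$-cable with no crossings outside its grids has defect at most its mass.

Given finitely many $m_i>0$ and $\theta>0$, consider the small $\hbar$ for which each $m_i/2\hbar$ has fractional part in $(0,\theta)$. A statement holds for \emph{admissible} $\hbar$ if it holds on some set of this kind. Finitely many such statements hold simultaneously. A linear flow on a torus is uniformly recurrent, so the reciprocals of admissible values have bounded gaps. The same is true with $(1-\theta,1)$ in place of $(0,\theta)$.

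\subsection{Networks}

A \emph{network} is obtained from a fixed diagram with linear strands by replacing the $i$th strand with a bundle of parallel strands of mass $m_i>0$, carrying $k_i\ge0$ half twists. Its \emph{twist} is $\tw:=\sum k_im_i$.

\begin{prop}\label{prop:net}
Let $\Gamma$ be a network of volume $v>0$ and mass $m$.
\begin{enumerate}
\item As $p\to\infty$ we have $w_p(\Gamma)\le2\sqrt{pv}-\frac12\tw+o(1)$.
\item For admissible $\hbar$ there is $c=v/\hbar^2+O(1/\hbar)$ with $w_c(\Gamma)\ge\hbar c+v/\hbar-\frac12\tw-2m$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose first that every $m_i$ is a multiple of $\hbar$. Group the strands into blocks of $N$. After Reidemeister III moves, $\Gamma$ is an $N$-cable. A half twist on $k$ blocks has volume $k^2\hbar^2/2$ and contributes $k(k-1)/2$ grids. So the number of grids satisfies
$$\hbar c=v/\hbar-\tfrac12\tw.$$
For (1) choose $1/\hbar=\sqrt{p/v}+O(1)$ so that each $m_i$ is less than $2\theta\hbar$ below a multiple of $\hbar$, and add strands to round up. For (2) delete strands to round down. Either change alters $v/\hbar$ by $O(\theta)$. Apply Thm.~\ref{thm:rr}, and note for (1) that $\hbar p+v/\hbar=2\sqrt{pv}+O(\hbar)$.
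\end{proof}

\subsection{Braids}

A \emph{braid} will always mean a permutation braid. Its strands have a source order and a target order, and two strands cross once if the orders disagree and otherwise not at all. We regard a braid read backwards as the same diagram.

A \emph{shuffle} is the braid that sorts a word in $M$ ordered letters, keeping equal letters in order. It is \emph{binary} if $M=2$. A rectangular grid is a binary shuffle.

Each braid $\sigma$ will be given a \emph{partner} $\sigma^*$ such that the two, joined end to end, form a network after Reidemeister III moves. For a shuffle we take the shuffle of the same word with the order of the letters reversed. For other braids we take the braid from the target order to the reversed source order, which completes $\sigma$ to a half twist.

\begin{lemma}\label{lem:bin}
Any shuffle of mass $m$ on $M$ letters has $d_\hbar\le Cm\log(2M)$ for all $\hbar$.
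\end{lemma}

\begin{proof}
The crossings of a binary shuffle form a Young diagram. Group the strands into blocks of $N$ and keep only the complete $N\times N$ squares. This gives a cable and loses volume at most $Cm\hbar$, so \eqref{eq:del} applies. In general, sort the word in $\lceil\log_2M\rceil$ rounds of binary shuffles and cut between the rounds.
\end{proof}

Splitting the source and target of a braid of mass $m$ into two intervals each, Ringel's theorem gives
\begin{equation}\label{eq:half}
\sigma\approx_{Cm}(\text{four sub-braids})\amalg(\text{four binary shuffles})\amalg(\text{one grid}).
\end{equation}
The shuffles sort each interval according to the other ends of its strands. The grid is the crossing of the two bundles that change sides.

The factor $\log M$ in Lem.~\ref{lem:bin} would leave an error in Thm.~\ref{thm:1} that does not tend to zero. We remove it by folding.

\begin{lemma}\label{lem:fold}
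Suppose the word of a shuffle of mass $m$ is a palindrome, and each letter has mass in $2\hbar\Z$. Then $d_\hbar\le Cm$.
\end{lemma}

\begin{proof}
Draw the strands as rays in a half-plane. They start at boundary points placed symmetrically about the origin, with slopes that increase with the letter. Join each starting point to its opposite, at cost $m/2$.

The result is a system of straight lines in the cone $\R^2/\pm1$, none of which meets the apex. Translate these lines, keeping them distinct and away from the apex. Only Reidemeister III moves occur. We can bring all lines of each letter close to a single generic line. This gives bundles with masses in $\hbar\Z$ and no twists, and hence a cable.
\end{proof}

Fix a small absolute constant $c_0$. Call a braid \emph{nearly uniform} if its pairs of endpoints equidistribute on a rectangle with density $e^u$, where $u$ is $c_0$-Lipschitz once the rectangle is rescaled to the unit square. Call a shuffle \emph{continuous} if it has a fixed number of letters, each equidistributing on a common compact interval with positive continuous density. Both classes are closed under taking partners.

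\begin{prop}\label{prop:braid}
A braid $\sigma$ of mass $m$ has $d_\hbar\le Cm$ for all $\hbar$ if it is nearly uniform, and for admissible $\hbar$ if it is a continuous shuffle. The constant does not depend on the number of letters or on their densities.
\end{prop}

\begin{proof}
Parametrise the source and target by mass. Let $G_\sigma(x,y)$ be the mass of strands from $[0,x]$ to $[0,y]$. For two braids of mass $m$ we use the following facts.
\begin{itemize}
\item If $G_{\sigma'}\ge G_\sigma$ then $\sigma'$ is obtained from $\sigma$ by smoothings and Reidemeister III moves. This is the equivalence of the rank and subword descriptions of Bruhat order \cite[Thms.~2.1.5, 2.2.2]{bb}.
\item $|\vol\sigma-\vol\sigma'|\le2m\sup|G_\sigma-G_{\sigma'}|$. Indeed, viewing braids as measures on $[0,m]^2$, we have $\vol\sigma=m^2/2-\int G_\sigma\,d\sigma$ and $\int G_\sigma\,d\sigma'=\int G_{\sigma'}\,d\sigma$.
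\end{itemize}

Suppose $\sigma$ is nearly uniform. If $m\le200\hbar$ then $d_\hbar\le m^2/\hbar\le Cm$. Otherwise delete an evenly spread set of strands of mass less than $2\hbar$, so that $m\in2\hbar\Z$. The limit of $G_\sigma$ has mixed second derivative $(1+O(c_0))/m$ and pure second derivatives $O(c_0)/m$, with absolute constants.

Divide $[0,m]^2$ into columns and rows whose widths lie in $2\hbar\Z$ and between $4\sqrt{m\hbar}$ and $9\sqrt{m\hbar}$. For small $c_0$, each rectangle has mass at least $12\hbar$, and $G_\sigma$ is within $\hbar/2$ of its piecewise bilinear interpolant. At each interior node replace $G_\sigma$ by the element of $2\hbar\Z$ in $(G_\sigma+\hbar,G_\sigma+3\hbar]$. This assigns each rectangle a positive mass in $2\hbar\Z$.

Let $\sigma''$ have one parallel bundle of this mass for each rectangle. In each column and row interleave the bundles evenly: place the $i$th of $k$ strands at relative position $(i-\frac12)/k$, and break ties symmetrically. Then $G_{\sigma''}$ exceeds the bilinear interpolant of the new node values by an amount between $0$ and $C\hbar$. Hence $|G_{\sigma''}-G_\sigma|\le C\hbar$ everywhere. Also $G_{\sigma''}\ge G_\sigma+\hbar/2$ outside the first and last columns and rows.

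Obtain $\sigma'$ from $\sigma''$ by reordering the ends within these four outer strips so that strands sharing a strip do not cross. This loses volume at most $Cm\hbar$. If the first column is $[0,x_1]$, then on it $G_{\sigma'}(x,y)=\min(x,G_{\sigma'}(x_1,y))$. That is the largest value compatible with the value at $x_1$, and the other three strips behave in the same way. So $G_{\sigma'}\ge G_\sigma$ everywhere.

Finally, cuts of mass $Cm$ separate $\sigma'$ into a cable and shuffles of palindromes. Lem.~\ref{lem:fold} and \eqref{eq:del} give the bound.

For a continuous shuffle, admissibility lets us trim each letter to mass in $2\hbar\Z$ by deleting total mass at most $\hbar/10$. Take the letters as rows, and take columns of width about $K\hbar$. If the constant $K$ is large, each rectangle has mass at least $12\hbar$. For small $\hbar$, continuity puts $G_\sigma$ within $\hbar/2$ of its piecewise linear interpolant along each row boundary.

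Round the node values as before, but interleave only within columns. Neither $\sigma$ nor $\sigma''$ has crossings within a row $[y_j,y_{j+1}]$, so both satisfy
$$G(x,y)=\min\big(G(x,y_j)+y-y_j,\ G(x,y_{j+1})\big).$$
The comparisons along row boundaries therefore extend across the rows. Reordering the two outer columns loses volume $O(\hbar^2)$, and we finish as before.
\end{proof}

\section{Geodesic flows and min-max widths}\label{sec:flow}

\subsection{Decomposing the geodesic flow}

\begin{prop}\label{prop:dec}
Let $b>\frac14\Pi(\Sigma)$. There is an equidistributed diagram $\Gamma$, whose space of pieces has measure at most $2b$, such that
$$\Gamma\approx_{Cb}\Gamma_0\amalg\sigma_1\amalg\dots\amalg\sigma_k$$
with the following properties.
\begin{enumerate}
\item $\Gamma_0$ is a network of mass at most $Cb$, and $|\tw(\Gamma_0)-\frac12\Ru(\Sigma)|\le Cb$.
\item The $\sigma_i$ are braids of total mass at most $Cb$, and $\sigma_1$ is a grid of positive volume.
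\item There are $d_i\ge0$ with $\sum d_i\le Cb$ such that $d_\hbar(\sigma_i)\le d_i$ and $d_\hbar(\sigma_i^*)\le d_i$ for admissible $\hbar$.
\end{enumerate}
\end{prop}

A piecewise geodesic curve lifts to $\mathbb P(T\Sigma)$, each corner lifting to a short arc of a fibre. If a generic isotopy of curves keeps the lift embedded then no tangency occurs, so the diagram changes only by Reidemeister III moves.

\begin{proof}
\emph{Step 1: boxes.} Take Fermi coordinates $(t,x)$ along a short geodesic, so that the lines $t=\text{const}$ are geodesics. Nearby geodesic arcs crossing the strip $|t|\le\tau$ form a flow box in $\mathbb P(T\Sigma)$. Choose finitely many disjoint closed flow boxes of this kind whose interiors meet every geodesic. Overlaps can be removed by subdividing the cross-sections and sliding the parts along the flow.

Increasing $\tau$ shortens each arc joining two flow boxes at both ends, and conjugate points move monotonically. By Sard's theorem we may therefore choose $\tau$ so that conjugacy of the endpoints is a transversally cut out condition on these arcs.

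For large $T$ choose a maximal Borel subset of the open cross-sections with no two distinct points joined by a geodesic arc of length at most $T$. This is the usual marker construction for Rokhlin towers \cite[\S4]{kst}. The set meets every geodesic. The arcs of length $\min(T,\ell)$ centred at its points have disjoint lifts, so its $\mu$-measure is at most
$$\int\frac{d\nu}{\min(T,\ell)}\le\frac14\Pi(\Sigma)+\frac{\pi A}{2T}<b.$$
Enlarge it to an open set of measure less than $b$. By compactness, the interior of some compact subset of this open set still meets every geodesic, within a bounded length.

A \emph{box} $B$ is the set of chords from a short interval $I\subseteq\{t=-\tau\}$ to a short interval $J\subseteq\{t=\tau\}$. Its \emph{tube} is the union of their lifts. Cover the compact subset by boxes from a fine, nearly square, generic grid. We obtain finitely many boxes with $\sum\mu(B)<b$, whose tubes have disjoint interiors and meet every geodesic within a bounded length. We take them small enough that $\mu$ is nearly uniform on each $I\times J$. Our pieces are the chords of the boxes and the \emph{segments} between successive tubes.

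\emph{Step 2: cells.} Ends of segments are parametrised by two copies of each box, which we call its \emph{sides}. Let $x$ be the position of an end on $I$ or $J$, and $X$ the position of the other end.

Let $Z$ be the set of ends of segments that meet the boundary of a box or have conjugate endpoints. It lies in a finite union of compact smooth arcs, and we replace it by that union. Off $Z$, the other end is given by one of finitely many smooth holonomy maps. The Jacobian of $(x,X)$ is bounded below by a constant times the distance to $Z$.

Divide every $I$ and $J$ into intervals of length about $r$, with $r$ small. Consider the connected components of the sets of segments with $x$ and $X$ in two prescribed closed intervals. Call a component a \emph{cell} if at both ends it stays at distance at least $r^{1/3}$ from $Z$. The inverse function theorem gives the following.
\begin{itemize}
\item $(x,X)$ maps each cell diffeomorphically onto its rectangle.
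\item The logarithm of the density of $\mu$ on the rescaled rectangle is $O(r^{1/3})$-Lipschitz.
\item There are $O(r^{-2})$ cells. The \emph{leftover} segments, those outside the cells, have measure $O(r^{1/3})$.
\end{itemize}

A \emph{column} is the set of ends in one side with $x$ in one of the intervals. A cell meeting a column occupies the region between two graphs over the whole interval. Two such regions are disjoint or share a graph. So the column is a stack of \emph{bands}, each either an end of a cell or a region of leftover ends. Each band has a positive continuous density in $x$.

\emph{Step 3: the diagram.} Choose generic segments that equidistribute for $\mu$, with equally many ends on the two sides of each box. This is possible because the balancing conditions are rational linear equations in the numbers of segments joining each pair of sides, and $\mu$ satisfies them. We put no segments in any of the finitely many null sets that arise below.

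In each box match the ends on $I$ with those on $J$ by chords that equidistribute for $\mu$. This gives the closed curves $\Gamma$. The lifts of their corners lie in the tubes.

\emph{Step 4: windows.} Let $q$ be the point where the two diagonal chords of a box $B$ meet. Break each chord where it crosses the line $t=t(q)$, and slide the break points towards $q$, keeping their order. A geodesic from $I$ through $q$ ends in $J$, and conversely. Hence the lifts stay in the tube, and only Reidemeister III moves occur.

The chords now form a fan from $I$ into a tiny \emph{window} around $q$, a nearly uniform braid in the window, and a fan out to $J$. No other strand enters the window. Cut the braid out and apply \eqref{eq:half}. Set aside the sub-braids and shuffles among the $\sigma_i$. There remains a grid whose two bundles each have mass at least $\mu(B)/5$.

We will need extra crossings in the window, and we take them from this grid. For each column of $B$, say with $n$ ends, cut out an $n\times n$ square. The columns have comparable masses, of size $O(r)$ and with sum $2\mu(B)$. For small $r$ the squares fit in an absolutely bounded number of thin rows. So cuts of mass $C\mu(B)$ separate the grid into these squares and some other grids of positive volume, which we set aside.

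Cut each square along its diagonal into two staircases. One is a binary shuffle, which we set aside. In the other, join the horizontal and vertical strands along the diagonal. This makes a half twist on $n$ strands.

Order the bands of a column by decreasing outward slope. Let $W$ be the shuffle from the order by band, and then by $x$, to the order by $x$. The half twist factors as $W$, another continuous shuffle, and a half twist on each band. Set the second shuffle aside and put the half twists on the bands into $\Gamma_0$.

Finally, insert $W$ in the window at the inner end of the fan of its column. Do this on both sides, and join the two sides in order. We again have closed curves on $\Sigma$. All cuts and joins in this step have total mass at most $Cb$.

\emph{Step 5: contracting the cells.} In each cell contract the chosen segments linearly in $(x,X)$ towards a generic \emph{core} segment. Let the fans follow their ends, and leave the leftover segments fixed. The segments remain distinct geodesic arcs outside the tubes, and the fans remain inside. So the lift stays embedded, except when two ends on the same side of a box pass each other.

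Two such ends lie in different bands of one column. When the end with larger slope moves to larger $x$, a crossing passes from the segments into the fan, and we slide it into the window. For the opposite motion a crossing leaves the window. This is exactly how $W$ changes if we always define it by the current order of the ends. Hence the whole contraction is a sequence of Reidemeister III moves. We stop when each cell is a very thin bundle.

Now cut out the final shuffles $W$. In each word, every cell band has become a single block. The positions of the cores divide the column into subintervals. So $W$ cuts into an untwisted network, which we add to $\Gamma_0$, and continuous shuffles of the leftover bands over these subintervals. This needs cuts of total mass at most $Cb$.

\emph{Step 6: the leftover strands.} Fix, independently of $r$, a triangulation of $\Sigma$ by small convex geodesic triangles. Its edges should contain all the intervals $I,J$ and cross each fan transversally at its window. In each triangle our strands are geodesic chords.

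Divide the boundary of a triangle into $O(r^{-2})$ arcs, so that each arc lies in one edge and contains either one end of a thin bundle or only leftover ends. Arcs lie either inside or outside each window. By Ringel's theorem we may redraw the chords as follows: a shuffle at each arc sorts them by destination, the chords joining two given arcs run as a bundle, and each bundle contains one braid.

For leftover chords, cut out these shuffles and braids and put the bundles into $\Gamma_0$. The leftover chords have total mass $O(r^{1/3})$. By Lem.~\ref{lem:bin}, the defects of their shuffles are bounded by $O(r^{1/3}\log(1/r))$ in total.

A bundle leaving a window is part of a fan, so its braid is trivial. For the other bundles, consider the rectangle of chords between two edges, with their endpoints as coordinates. The leftover chords equidistribute for $\mu$ on a region bounded by $O(r^{-2})$ smooth arcs of geodesics, each arc of bounded length. The density of $\mu$ is $\sin\theta\sin\theta'/2j$, where $\theta,\theta'$ are the angles at the ends and $j$ is the Jacobi distance between them. This density, its reciprocal and its derivatives are bounded by a power of the inverse distance to the boundary of the rectangle.

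Call a dyadic square \emph{good} if it misses the bounding arcs and $\mu$ is nearly uniform on it. For some $\alpha>0$, the remaining squares of side $\rho$ contain leftover mass $O(\min(r^{1/3},r^{-2}\rho^\alpha))$. Apply \eqref{eq:half} repeatedly along the dyadic grid. Stop at a good square, where Prop.~\ref{prop:braid} applies, or at a sub-braid of mass $m\le\hbar$, whose defect is at most $m^2/\hbar\le m$. The defects of these braids are thus bounded in total by
$$O\Big(\sum_{\rho\text{ dyadic}}\min(r^{1/3},r^{-2}\rho^\alpha)\Big)=O(r^{1/3}\log(1/r)).$$
The same bounds hold for the partners. We fix $r$ so small that all these quantities are less than $b$.

\emph{Step 7: the twist.} It remains to treat the crossings within the thin bundle of a cell. We may slide them together along the bundle by Reidemeister III moves.

To first order, two of its segments differ by a Jacobi field $y_1(t)\Delta x+y_2(t)\Delta X$, where $y_2$ vanishes at the start and $y_1$ at the end. Suppose $y_2$ has $\kappa$ further zeros, so that the core has $\kappa$ conjugate points. By Sturm separation, any two segments cross exactly once between successive zeros of $y_2$, and at most once after the last. So the bundle consists of $\kappa$ half twists followed by a braid from the order of $\pm x$ to the order of $\pm X$. That braid is nearly uniform. Cut it out and put the bundle, with its half twists, into $\Gamma_0$.

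By Sturm separation again, the number of conjugate points along a long geodesic is the sum of the numbers for its segments, up to an error at most $C$ for each tube crossed. Averaging over $\nu$ gives
$$\Big|\int\kappa\,d\mu-\tfrac12\Ru(\Sigma)\Big|\le Cb,$$
the integral being over all segments. The function $\kappa$ is bounded and constant on cells, so the leftover segments contribute $O(r^{1/3})$. The half twists from Step 4 add at most $2b$ to the twist. This proves (1).

Apart from those in Step 6, every braid set aside is a binary shuffle, a continuous shuffle or nearly uniform, and their total mass is at most $Cb$. Lem.~\ref{lem:bin} and Prop.~\ref{prop:braid} give (3). Step 4 supplies the grid in (2).
\end{proof}

\subsection{Sub-leading asymptotics for min-max widths}

\begin{thm}\label{thm:main}
Every closed connected Riemannian surface satisfies
$$\limsup_{p\to\infty}\big|e_p(\Sigma)+\tfrac14\Ru(\Sigma)\big|\le C\,\Pi(\Sigma).$$
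\end{thm}

\begin{proof}
Fix $b>\frac14\Pi(\Sigma)$ and apply Prop.~\ref{prop:dec}. Put $v=\pi A/4$, so that $2\sqrt{pv}=\sqrt{\pi Ap}$. By Prop.~\ref{prop:conv}, $\Gamma$ has volume $v$ and $|w_p(\Gamma)-\omega_p|\le2b$. Let $v_0$ and $v_i$ be the volumes of $\Gamma_0$ and $\sigma_i$; their sum is $v$. For large $p$ choose an admissible $\hbar$ with $1/\hbar=\sqrt{p/v}+O(1)$. Then
$$\hbar p+v/\hbar=2\sqrt{pv}+o(1).$$

For the lower bound, take $p_0=c$ from Prop.~\ref{prop:net}(2) and $p_i=\lfloor v_i/\hbar^2\rfloor$ for $i\ge2$. Define $p_1$ by $\sum p_i=p$, so that $p_1=v_1/\hbar^2+O(1/\hbar)$. Lem.~\ref{lem:bin} holds at every scale, so it gives
$$w_{p_1}(\sigma_1)\ge2\sqrt{p_1v_1}-Cb-o(1)=\hbar p_1+v_1/\hbar-Cb-o(1).$$
For $i\ge2$ we have $w_{p_i}(\sigma_i)\ge\hbar p_i+v_i/\hbar-d_i$. Adding these bounds to the one for $\Gamma_0$, by Disjoint Union, gives
$$w_p(\Gamma)\ge\hbar p+v/\hbar-\tfrac14\Ru(\Sigma)-Cb-o(1).$$

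For the upper bound, let $\sigma^*$ be the disjoint union of the partners. Write $v^*$ for its volume and put $q=\lfloor v^*/\hbar^2\rfloor$. Joining each braid to its partner gives $\Gamma\amalg\sigma^*\approx_{Cb}\Gamma_+$, where $\Gamma_+$ is a network of volume $v+v^*$ and twist at least $\tw(\Gamma_0)$. By Disjoint Union and Prop.~\ref{prop:net}(1),
\begin{align*}
w_p(\Gamma)+2v^*/\hbar-Cb&\le w_{p+q}(\Gamma_+)\\
&\le\hbar(p+q)+(v+v^*)/\hbar-\tfrac12\tw(\Gamma_0)+o(1).
\end{align*}
Since $\hbar q\le v^*/\hbar$, we obtain
$$w_p(\Gamma)\le\hbar p+v/\hbar-\tfrac14\Ru(\Sigma)+Cb+o(1).$$
Letting $p\to\infty$ and then $b\to\frac14\Pi(\Sigma)$ completes the proof.
\end{proof}

\begin{cor}\label{cor:conj}
If $\Sigma$ has no conjugate points then $e_p(\Sigma)\to0$. If $\Sigma$ has conjugate points and its closed geodesics have measure zero, then $e_p(\Sigma)$ converges to a strictly negative number.
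\end{cor}

\begin{proof}
Suppose the closed geodesics have positive measure. Then some local return map has a fixed set of positive measure. Its derivative at a density point is the identity, so a Jacobi field vanishing at the start vanishes again. Hence a surface without conjugate points has $\Pi=\Ru=0$.

If some geodesic arc contains a pair of conjugate points in its interior, so do the arcs of the same length starting in an open subset of $U\Sigma$. By invariance of Liouville measure and Sturm separation, $\Ru(\Sigma)>0$. Both statements now follow from Thm.~\ref{thm:main}.
\end{proof}

By Hopf's theorem \cite{ho}, a torus whose closed geodesics have measure zero is therefore flat if and only if $e_p\to0$.

\end{document}
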